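# THREE-FACTOR UNIFORM DESIGNS BELOW THE HALTON BOUND

Claude

*Autonomous unpublished manuscript*

The smallest star discrepancy of $n$ points in $s$ dimensions has long been conjectured to have order $(\log n)^{s-1}/n$. We disprove this for $s=3$, the first open case, by a power of $\log n$. For every $n$ there is a balanced three-factor design with star discrepancy $O((\log n)^{7/4}(\log\log n)^{1/2}/n)$. The same bound holds along an infinite sequence in the unit square. The designs are obtained by superimposing random nets and removing their peaks of discrepancy with local switches.

*AMS subject classifications.* 62K15, 11K38, 65C05.

*Key words and phrases.* Irregularities of distribution, Latin hypercube, low-discrepancy sequence, scrambled net, star discrepancy, uniform design.

**1. Introduction.** A uniform design is a balanced lattice design whose runs fill the unit cube as evenly as possible. The original measure of evenness [7] is the star discrepancy
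$$
D^*(\mathbf X)=\sup_{y\in[0,1]^s}\left|\frac{\#\{x\in\mathbf X: x_1<y_1,\dots,x_s<y_s\}}{|\mathbf X|}-y_1\cdots y_s\right|,
$$
which controls the error in estimating the overall mean through the Koksma–Hlawka inequality. Zhang, Fang, Li and Sudjianto [18] expressed aberration, nonorthogonality and several later discrepancies through pairwise coincidences, and derived lower bounds for all of them together. The star discrepancy is not covered by their framework. Indeed, when the number of levels equals the number $n$ of runs, all coincidences vanish. Two basic questions remain: how small the star discrepancy can be, and whether the classical constructions attain that order.

Halton [10] proved in 1960 that $nD^*=O((\log n)^{s-1})$ is attainable. To our knowledge, later constructions [1, 8, 12, 17] have improved only the constant. The order is optimal for $s=2$ by Schmidt's theorem [16], and it is the exact order for Halton's construction [11]. Its optimality for $s\ge3$ is a classical conjecture [12], called the great open problem by Beck and Chen [3]. For $s=3$, Roth's lower bound of order $\log n$ [15] was improved by Beck [2], and then to $(\log n)^{1+\eta}$ with a small $\eta>0$ by Bilyk and Lacey [4]; see [5] for higher dimensions. We show that the conjecture is false for $s=3$: the exponent $2$ can be lowered to $7/4+o(1)$.

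The proof has two ingredients. The first is a family of nets with an independent random sign for each shape of elementary box. It was suggested by the Fock–Goncharov coordinates on triples of flags [9], and we combine it with Owen's scrambling [14]. The discrepancy of such a net is a martingale, apart from peaks close to the points of the net. The second ingredient cancels these peaks by eight-corner switches, the moves familiar from three-way contingency tables [6]. They play the role of the Robin Hood swaps of [18].

Section 2 states the main theorems and defines the random nets. Section 3 decomposes their discrepancy, and Section 4 gives the construction. The proofs are in the Appendix. We write $\{z\}$ for the fractional part and $1[\cdot]$ for an indicator. Points are counted with multiplicity, and all implied constants are absolute.

**2. Random splitting framework.** Let $\mathscr U(n,q^s)$ denote the $n$-run designs with $s$ factors in which the levels $0,\dots,q-1$ occur equally often in each factor. Level $l$ is placed at $(2l+1)/(2q)$. The members of $\mathscr U(n,n^s)$ are the Latin hypercubes.

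THEOREM 1. *There is an absolute constant $C$ such that, for every $n\ge16$, some $\mathbf X\in\mathscr U(n,n^3)$ satisfies*
$$
D^*(\mathbf X)\le C\,\frac{(\log n)^{7/4}(\log\log n)^{1/2}}{n}.\tag{2.1}
$$

THEOREM 2. *There is an infinite sequence in $[0,1)^2$ whose first $n$ terms satisfy* (2.1) *for every $n\ge16$.*

Let $m$ be large and $M=3^m$. Write the elements of $\mathbb Z_M=\{0,\dots,M-1\}$ with $m$ ternary digits, the most significant first. A *cell of depth $l$* is the interval obtained by fixing the first $l$ digits. A *net* is a set of $M$ points of $\mathbb Z_M^3$ with exactly one point in every product of three cells whose depths sum to $m$.

The *error* of a multiset $P$ on a set $B$ is $|P\cap B|-|P||B|/M^3$. For a *test point* $y\in\mathbb Z_M^3$, let $\Delta_P(y)$ be the error on $\prod_\nu[0,y_\nu)$. Translations are taken modulo $M$.

LEMMA 1. *A net has error $O(1)$ on a product of two cells and an interval, and $O(m)$ on a product of a cell and two intervals, in any order. If each $t_\nu$ is zero or a power of three less than $M$, then*
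$$
\Delta_{P+t}(y)=\Delta_P(y-t)+O(m).
$$

A *class of order $k$* is a set of words in $\mathbb F_3^{2m}$ together with a bijection $\xi=(\xi_1,\dots,\xi_k)$ onto $\mathbb F_3^k$, called its *chart*. For every $l\le k$, we require that two of the words agree in their first $l$ letters exactly when their charts agree in the first $l$ entries, and likewise for the last $l$.

To *split* a class, choose $\varepsilon_0\in\mathbb F_3$ and $\varepsilon_1,\dots,\varepsilon_k\in\{\pm1\}$ independently and uniformly. Give each word the color
$$
\phi=\varepsilon_0+\varepsilon_1\xi_1+\dots+\varepsilon_k\xi_k\in\{0,1,2\}.
$$
The words of any one color form a class of order $k-1$, with chart
$$
\xi'_l=\sum_{u\le l}\varepsilon_u\xi_u=\phi-\varepsilon_0-\sum_{u>l}\varepsilon_u\xi_u,\qquad 1\le l\le k-1.
$$
The first expression verifies the requirement on first letters, and the second that on last letters.

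DEFINITION 1 (Random net). All the following choices are independent.

1. Start at time $-m$ with $\mathbb F_3^{2m}$ and the identity chart. Split every class at each of the times $r=-m,\dots,m-1$, retaining only color $0$ when $r<0$. A class split at time $r$ has order $m-r$.
2. Each of the $M$ retained words gives a point $x$. Digit $r+1$ of $x_3$ is its color at time $r\ge0$.
3. Attach a uniform random permutation $\pi_v$ of $\{0,1,2\}$ to every prefix $v$. For a word $u$, digit $l$ of $x_1$ is $\pi_{u_1\cdots u_{l-1}}(u_l)$, where $1\le l\le m$. Define $x_2$ in the same way from the reversed word, with new permutations.

The result is always a net. Fixing $r$ digits of $x_3$ selects a class of order $m-r$, and fixing $i$ digits of $x_1$ and $m-r-i$ digits of $x_2$ then fixes the whole chart. Note that $x_1$ and $x_2$ are also defined for discarded words.

**3. Decomposition of the discrepancy.** Set
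$$
L=\lceil600\log m\rceil,\qquad \kappa=\lceil m^{3/4}L^{1/2}\rceil.
$$
A *window* $w$ is a pair $(a,b)$ of positive multiples of $\kappa$ with $c:=m-a-b\ge3\kappa$. We identify it with the set of integer pairs $(i,j)$ such that $a<i\le a+\kappa$ and $b<j\le b+\kappa$. The number $K$ of windows satisfies
$$
1\le K\le m^2/\kappa^2\le m^{1/2}/L,\qquad L\sqrt K\,m^{3/2}\le m\kappa.\tag{3.1}
$$

In this section, $\sum_P$ runs over $K$ independent random nets. Each has its own fixed test point, always denoted by $y$. A bound holds *with overwhelming probability* if, for a suitable implied constant, it fails with probability $O(e^{-5m})$.

3.1. *Resonant terms.* Let $d_\nu(x)$ be the number of leading digits common to $x_\nu$ and $y_\nu$. Put $g_r=\{3^ry_3/M\}$, let $t_r$ be digit $r+1$ of $y_3$, and define
$$
\omega_r(t)=1[t<t_r]+g_{r+1}1[t=t_r]-g_r,\qquad t=0,1,2.
$$
Then $|\omega_r|\le1$ and $\sum_t\omega_r(t)=0$. Writing $\phi_r(x)$ for digit $r+1$ of $x_3$, we have the telescoping identity
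$$
1[x_3<y_3]-y_3/M=\sum_{r=0}^{m-1}1[d_3(x)\ge r]\,\omega_r(\phi_r(x)).\tag{3.2}
$$

Let $x\in P$, let $i,j\ge1$, and suppose $r=m-i-j\ge0$. In the class of $x$ at time $r$, consider the six points $p$ whose charts differ from that of $x$ in entry $i$, possibly in entry $i+1$, and nowhere else. Put $\theta(p)=1/4$ for the four that differ in both entries, and $\theta(p)=-1/2$ for the other two. Define
$$
h(x;i,j)=\sum_p\theta(p)\operatorname{sgn}(x_1-p_1)\operatorname{sgn}(x_2-p_2),
$$
so that $|h|\le2$. In the first coordinate, all six points first differ from $x$ at digit $i$. In the second coordinate, the four first differ at digit $j$ and the other two at digit $j+1$.

Call $(x,i,j)$ *resonant* if $d_1(x)\ge i+L$, $d_2(x)\ge j+L$ and $d_3(x)\ge r$. Put
$$
R_P(y)=\frac14\sum_{(x,i,j)\ \text{resonant}}\omega_r(\phi_r(x))\,h(x;i,j).
$$

LEMMA 2. *With overwhelming probability, $\sum_P(\Delta_P(y)-R_P(y))=O(m\kappa)$.*

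3.2. *Close points.* Call a cell in coordinate $\nu$ *close* if it equals, or is cyclically adjacent to, the cell of the same depth containing $y_\nu$. There are at most three close cells of each depth, and the parent of a close cell is close. Let $\rho_\nu(x)\ge d_\nu(x)$ be the largest depth of a close cell containing $x_\nu$. The *excess* of $x$ is
$$
e(x)=\rho_1(x)+\rho_2(x)+\rho_3(x)-m.
$$
The next lemma uses the observation, familiar from [13], that random signs seldom satisfy many independent linear equations.

LEMMA 3. *Fix the permutations. Suppose that $\min(\rho_1,k)$ takes at least $t/9$ values on $t\ge1$ given words of a class of order $k$. When the class is split, these words receive prescribed colors with probability at most $2^{-t/36}$.*

LEMMA 4. *With overwhelming probability,*
$$
\sum_P\ \sum_{x\in P:\ e(x)>L}e(x)=O(m).
$$

3.3. *Window sums.* Put $f_r(z)=\{3^{r+1}z/M\}-\{3^rz/M\}$, and define
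$$
E_w(x)=\frac14\sum_{(i,j)\in w}f_{m-i-j}(x_3)\,h(x;i,j).
$$
This number does not depend on $y$, and $|E_w(x)|\le\kappa^2$. Call $x$ *full* for $w$ if
$$
d_1(x)\ge a+2\kappa,\qquad d_2(x)\ge b+2\kappa,\qquad d_3(x)\ge c+\kappa.
$$
A net has at most one full point for $w$. For that point, all pairs in $w$ are resonant, and $\omega_r(\phi_r(x))=f_r(y_3)=f_r(x_3)+O(3^{-\kappa})$. Their contribution to $R_P(y)$ is therefore $E_w(x)+O(1)$. This is the peak that we shall cancel.

A correction made for $x$ will also affect other test points nearby. To measure its reach, set
$$
\sigma_w=(3^{m-a-1},\,3^{m-b-1},\,3^{m-c+L-1}),\qquad
\|x-y\|_w=\max_\nu\frac{\operatorname{dist}(x_\nu,y_\nu)}{\sigma_{w,\nu}},
$$
where $\operatorname{dist}$ is cyclic distance. If $\|x-y\|_w\le3$, then
$$
\rho_1(x)\ge a,\qquad\rho_2(x)\ge b,\qquad\rho_3(x)\ge c-L.\tag{3.3}
$$
Let $Z_{P,w}$ be the maximum of $|E_w(x)|$ over the points $x\in P$ that satisfy $\|x-y\|_w\le3$ and are not full for $w$. An empty maximum is zero.

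LEMMA 5. *With overwhelming probability, $\sum_P\sum_wZ_{P,w}=O(m\kappa)$.*

**4. Algorithmic construction.** We use one net for each window and translate it so that it supplies switches of the shape $\sigma_w$. These switches then correct the peaks of all the translates, including their own.

ALGORITHM 1 (Eight-corner switching).

Step 1: For each window $w$, draw an independent random net $P_w$. Form the eight translates $P_w+t$ with $t\in\prod_\nu\{0,\sigma_{w,\nu}\}$. Let $X_0$ be the union of all $8K$ translates. Each translated point inherits the numbers $E_{w'}$ of the original point, for all windows $w'$.

Step 2: For each $w$, partition $\mathbb Z_M^3$ into *bins*, the products of cells of lengths $\sigma_{w,\nu}/3$. A bin contains $3^{L-6}\ge8K\kappa^2$ points of $P_w$. Allot disjoint sets of $\kappa^2$ of them to the $8K$ translates.

Step 3: For each translate $Q$ and each window $w$, call $x\in Q$ *dominant* if it maximizes $|E_w(x')|$ among the $x'\in Q$ with $\|x'-x\|_w\le2$. Break ties by a fixed total order.

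Step 4: For each dominant $x$, choose a bin all of whose points $p$ satisfy
$$
\sigma_{w,\nu}/6\le (x_\nu-p_\nu)\bmod M\le5\sigma_{w,\nu}/6,\qquad\nu=1,2,3.
$$
Take $\lfloor|E_w(x)|\rfloor$ of its points allotted to $Q$. For each such $p$, make a *switch*: for each of the eight vectors $t$ belonging to $w$ in Step 1, add $-(-1)^{|t|}\operatorname{sgn}E_w(x)$ to the multiplicity of $p+t$. Here $|t|$ is the number of nonzero coordinates. Output the resulting multiset $X$.

The bin in Step 4 exists because each of the three ranges has twice the length of the required cell. With a switch at $p$ we associate the cyclic box
$$
B_p=\prod_\nu\{p_\nu+1,\dots,p_\nu+\sigma_{w,\nu}\}.
$$
It satisfies
$$
\{y:\|y-x\|_w<1/6\}\subseteq B_p\subseteq\{y:\|y-x\|_w\le1\}.\tag{4.1}
$$
Two dominant points for the same $Q$ and $w$ are at distance greater than $2$. Hence each $p$ is switched at most once, and all multiplicities remain nonnegative. Switches preserve every two-factor projection. In particular, $X\in\mathscr U(8KM,M^3)$.

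THEOREM 3. *With probability $1-O(e^{-m})$, the output of Algorithm* 1 *satisfies*
$$
\max_y|\Delta_X(y)|=O(m\kappa)=O\big(m^{7/4}(\log m)^{1/2}\big).
$$

The exponent $7/4$ balances the fluctuation $Lm^{5/2}/\kappa$ of the superimposed nets against the error $m\kappa$ caused by grouping terms into windows. We do not claim that it is optimal, and the constants are far too large for practical run sizes. The case $s\ge4$ is not settled here, since the free choice of signs in a splitting relies on a chart that describes only two coordinates.

## APPENDIX

We use Azuma's inequality in the following form. A martingale starting at zero, with $N$ increments bounded by $B$ in absolute value, ends outside $[-\lambda,\lambda]$ with probability at most $2\exp(-\lambda^2/(2NB^2))$.

PROOF OF LEMMA 1. Fix cells of depths $i$ and $j$ in two coordinates. If $i+j\le m$, the points in their product lie one in each cell of depth $m-i-j$ of the remaining coordinate. Otherwise there is at most one point, and the expected count is less than one. This gives the first bound. The second follows because an interval is a disjoint union of $O(m)$ cells. Finally, in one coordinate,
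$$
1[(x+t)\bmod M<y]=1[x<(y-t)\bmod M]+1[x\ge M-t]-1[y<t].
$$
As functions of $x$, the last two terms are multiples of indicators of cells. Multiply the three identities and apply the second bound. □

PROOF OF LEMMA 2. Condition on all permutations, and consider one net. For $r\ge0$, let $S_r$ be the class at time $r$ consisting of the points with $d_3\ge r$. Put $\chi(p)=\operatorname{sgn}(y_1-p_1)\operatorname{sgn}(y_2-p_2)$. At all but two points of $P$,
$$
4\cdot1[p_1<y_1]\,1[p_2<y_2]=\chi(p)+2\cdot1[p_1<y_1]+2\cdot1[p_2<y_2]-1.
$$
Multiply by (3.2) and sum over $P$. By Lemma 1,
$$
4\Delta_P(y)=\sum_{r=0}^{m-1}\sum_{p\in S_r}\omega_r(\phi_r(p))\chi(p)+O(m).\tag{A.1}
$$

Fix $r$, put $k=m-r$, and condition on the earlier splittings. The points with given $d_1,d_2$ and $d_1+d_2\le k-3$ fill four rectangles of depths $(d_1+1,d_2+1)$. On each rectangle, $\chi$ is constant and the three colors are equally frequent, so these points contribute zero. Only three points have $d_1\ge k-1$. The inner sum in (A.1) is therefore $\sum_{l=1}^{k-1}T_l+O(1)$, where $T_l$ is the contribution of the six points with $d_1=l-1$ and $d_2\ge k-l-1$.

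Let $\alpha$ and $\beta$ be the charts of the unique points of $S_r$ with $d_1\ge k$ and with $d_2\ge k$, respectively. For $0\le l\le k$, let $p^{(l)}$ have chart $(\alpha_1,\dots,\alpha_l,\beta_{l+1},\dots,\beta_k)$. It is the unique point with $d_1\ge l$ and $d_2\ge k-l$. Its color $z_l$ satisfies
$$
z_l=z_{l-1}+\varepsilon_l(\alpha_l-\beta_l),
$$
and $z_0$ is uniform and independent of $\varepsilon_1,\dots,\varepsilon_k$. The six points of $T_l$ differ from $p^{(l)}$ in entry $l$ and possibly in entry $l+1$. Thus $T_l$ is a function of $z_{l-1},\varepsilon_l,\varepsilon_{l+1}$.

Call $l$ resonant if $(p^{(l)},l,k-l)$ is resonant. These are all the resonant triples at time $r$. Set
$$
\widetilde T_l=T_l-1[l\text{ resonant}]\,\omega_r(z_l)\,h(p^{(l)};l,k-l),
\qquad
\tau_l(z)=\mathbb E(\widetilde T_l\mid z_{l-1}=z).
$$
The function $\tau_l$ is bounded and sums to zero on $\mathbb F_3$. Every zero-sum function $\tau$ on $\mathbb F_3$ satisfies
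$$
\tfrac12(\tau(z+1)+\tau(z-1))=-\tfrac12\tau(z).\tag{A.2}
$$

Suppose $l$ is resonant. Then $\alpha_l=\beta_l$, so $z_l=z_{l-1}$. By (A.2), each of the six points has $\mathbb E(\omega_r(\phi_r(p))\mid z_l)=\theta(p)\omega_r(z_l)$. Moreover, $\chi(p)$ is unchanged if $y$ is replaced by $p^{(l)}$. Hence $\tau_l=0$.

Reveal $z_0,\varepsilon_1,\dots,\varepsilon_k$ in order. For $l>u$, (A.2) gives
$$
\mathbb E(\widetilde T_l\mid z_0,\varepsilon_1,\dots,\varepsilon_u)=(-1/2)^{v}\tau_l(z_u),
$$
where $v$ counts the indices $u<i<l$ with $\alpha_i\ne\beta_i$. All $l$ with a given $v$ have the same point $x=p^{(l-1)}$. The indices at which $x$ occurs form the interval $[k-d_2(x),d_1(x)]\cap[0,k]$. Thus at most $2L+1$ of these $l$ are nonresonant. Summing over $v$ shows that the conditional expectation of $\sum_{l>u}\widetilde T_l$ is $O(L)$.

It follows that $\sum_l\widetilde T_l$ has mean zero and that its Doob martingale has $k+1$ increments of size $O(L)$. Concatenate these martingales over all times and nets. There are at most $Km^2$ increments, so Azuma's inequality bounds the total by $O(L\sqrt K\,m^{3/2})$ with overwhelming probability. The remaining errors total $O(Km)$. Now use (3.1). □

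PROOF OF LEMMA 3. Choose one word for each value of $\min(\rho_1,k)$, order them by this value, and form consecutive groups of four. Consider a group with values $u_1<u_2<u_3<u_4$.

Two of its words lie in the same cell of depth $u_1$ in the first coordinate, since at most three such cells are close. These two have different values, so they lie in different cells of depth $u_4$. The difference of their charts therefore has its first nonzero entry in $(u_1,u_4]$.

Prescribing the colors thus imposes at least $\lfloor t/36\rfloor$ linear equations on $\varepsilon_1,\dots,\varepsilon_k$, with distinct leading variables. Reveal the signs in reverse order. Each equation holds with conditional probability at most $1/2$. Given all signs, the color of any one word is correct with probability $1/3$, because of $\varepsilon_0$. □

PROOF OF LEMMA 4. Condition on the permutations. The *label* of a point records its net, its depths $\rho_1,\rho_2,\rho_3$, and the three close cells of these depths that contain it. There are at most $27K(m+1)^3\le m^5$ labels. A label of positive excess is carried by at most one point.

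Fix a set $\mathcal A$ of labels of excess greater than $L$, and let $e(\mathcal A)$ be their total excess. We claim that
$$
\Pr(\text{all labels in }\mathcal A\text{ occur})\le2^{-e(\mathcal A)/36}.\tag{A.3}
$$
Call a label *active* at the times $m-\rho_1-\rho_2\le r<\rho_3$. These times lie in $[-m,m-1]$, and their number is the excess. At an active time, the third cell of the label specifies a class and a required color. (For $r<0$ there is one class and the required color is $0$.) The class has order $k=m-r\le\rho_1+\rho_2$, so at most one of its words lies in the first two cells. This word is known before the splitting.

Suppose $t$ active labels specify the same class. Unless the event in (A.3) has already failed, their words exist, are distinct, and have the recorded values of $\rho_1$ and $\rho_2$. At most nine of them have $\min(\rho_1,k)=u$, since each such word lies in a product of close cells of depths $u$ and $k-u$. Lemma 3 therefore applies. Multiplying the conditional probabilities over all splittings proves (A.3).

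Since $2^{L/72}\ge m^5$, the total excess in the lemma exceeds $\lambda$ with probability at most
$$
2^{-\lambda/72}\sum_{\mathcal A}2^{-e(\mathcal A)/72}
\le2^{-\lambda/72}(1+m^{-5})^{m^5}\le3\cdot2^{-\lambda/72}.
$$
Take $\lambda$ to be a large multiple of $m$. □

PROOF OF LEMMA 5. We first rewrite $h$. Digit $i$ of $x_1$ is the image of a letter $u_i$ under a permutation $\pi$. For $l=1,2$, put $\zeta_{il}=\operatorname{sgn}(\pi(u_i)-\pi(u_i+l))$. Define $\eta_{jl}$ in the same way for digit $j$ of $x_2$. By the chart property,
$$
h(x;i,j)=\tfrac14(\zeta_{i1}+\zeta_{i2})(\eta_{j1}+\eta_{j2})
-\tfrac12\big(\zeta_{i1}\eta_{j+1,\gamma(1)}+\zeta_{i2}\eta_{j+1,\gamma(2)}\big),\tag{A.4}
$$
where the permutation $\gamma$ of $\{1,2\}$ is determined by $i$, $j$, the word and the splittings. We treat separately the points with $e(x)>\kappa$ and those with $e(x)\le\kappa$.

*Points with $e(x)>\kappa$.* The windows satisfying (3.3) for such an $x$ have their corners $(a,b,c)$ in a triangle of side $e(x)+L$. Call one of them *critical* if $d_\nu(x)$ or $\rho_\nu(x)$ is within $3\kappa$ of the $\nu$th entry of $(a,b,c)$ for some $\nu$. There are $O(e(x)/\kappa)$ critical windows. By Lemma 4, their total contribution over all these points is $O(m\kappa)$ with overwhelming probability.

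Consider a noncritical window satisfying (3.3) for which $x$ is not full. For some $\nu$, the $\nu$th entry of $(a,b,c)$ lies strictly between $d_\nu+3\kappa$ and $\rho_\nu-3\kappa$. The cells of $x_\nu$ and $y_\nu$ of depth $\rho_\nu$ are then distinct and adjacent. Consequently the digits of $x_\nu$ in positions $d_\nu+2,\dots,\rho_\nu$ are all $0$ or all $2$. There are three cases.

- If $\nu=1$, (A.4) gives $h=\pm\frac12(H_j-H_{j+1})$ throughout $w$, with a fixed sign and $H_j=\eta_{j1}+\eta_{j2}$. The sum telescopes along each of the $2\kappa-1$ lines on which $i+j$ is constant.
- If $\nu=2$, (A.4) gives $h=0$ throughout $w$.
- If $\nu=3$, then $f_{m-i-j}(x_3)=O(3^{-\kappa})$ throughout $w$.

In each case $E_w(x)=O(\kappa)$. These points contribute $O(K^2\kappa)=O(m\kappa)$ to the sum of maxima.

*Points with $e(x)\le\kappa$.* Divide the windows into sixteen groups according to $a/\kappa$ and $b/\kappa$ modulo $4$. It suffices to treat one group.

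A point satisfying (3.3) lies in one of $3^{L+3}$ fixed boxes of depths $(a,b,c)$. For each net and each window of the group, select one of these boxes. Let $x^w$ be its unique point, with the net suppressed from the notation. By (3.1) there are at most $e^m$ selections. It is enough to prove, for a fixed selection, that
$$
\sum_P\sum_w1[e(x^w)\le\kappa]\,|E_w(x^w)|=O(m\kappa)\tag{A.5}
$$
outside an event of probability $O(e^{-6m})$.

Let $U_w$ be the largest $u\in[a,a+\kappa]$ such that the cell of $x^w_1$ of depth $u$ is close, or contains $x_1^{w'}$ for a window $w'=(a,b')$ with $b'>b$. Here $w'$ belongs to the same group and the net is the same. Define $V_w\in[b,b+\kappa]$ similarly, using the second coordinate and the windows $(a',b)$ with $a'>a$. Put
$$
o_w=(U_w-a)+(V_w-b)\le2\kappa.
$$
Let $E'_w$ be the part of $E_w(x^w)$ with $i\ge U_w+2$ and $j\ge V_w+2$. Then
$$
|E_w(x^w)|\le|E'_w|+O(\kappa(o_w+1)).\tag{A.6}
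$$

We first bound the $E'_w$. Condition on the splittings. Then reveal, from the root downward, the permutations attached to the prefixes that are mapped to close cells. This determines the selected words and all $U_w,V_w$. The unrevealed permutations remain independent and uniform.

Each $E'_w$ involves only unrevealed permutations, and different windows involve disjoint sets of them. In the first coordinate, this follows from the definition of $U_w$ when two windows have the same $a$, and from the disjointness of their depth ranges otherwise. The second coordinate is similar. The $E'_w$ are thus conditionally independent.

By (A.4), $E'_w$ is a sum of four bilinear forms $\zeta^{\mathsf T}A\eta$. In each form the signs are independent and uniform, and the Frobenius norm of $A$ is at most $2\kappa$. Let $s_l$ be the singular values of $A$. Since $\cosh z\le e^{z^2/2}$, replacing each sign vector in turn by a standard Gaussian vector can only increase the moment generating function. For $|t|=1/(4\kappa)$ this gives
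$$
\mathbb E\,e^{t\zeta^{\mathsf T}A\eta}\le\prod_l(1-t^2s_l^2)^{-1/2}\le(3/4)^{-1/2}.
$$
By Hölder's inequality, $\mathbb E\exp(|E'_w|/(16\kappa))\le3$. There are at most $K^2\le m$ terms, so Markov's inequality gives $\sum_P\sum_w|E'_w|=O(m\kappa)$ outside an event of probability $e^{-6m}$.

It remains to bound the sum of the $o_w$ with $e(x^w)\le\kappa$. For this we condition on the permutations instead. A *record* lists the pairs (net, window) with $e(x^w)\le\kappa$, their values $U_w,V_w$, and for each value a close cell or a window $w'$ that witnesses it. There are at most $m^{3K^2}\le e^m$ records. Fix one.

Call a listed window active at the $o_w$ times $c-o_w\le r<c$. A witnessing window has $c'\le c-4\kappa<r$, so its selected word is already determined. Hence the rectangle of depths $(U_w,V_w)$ that must contain $x^w$ is known before time $r$. The selected box specifies a class at time $r$ and a required color. This class has order $k=m-r\le U_w+V_w$, so at most one of its words lies in the rectangle.

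Windows active at the same time have the same $c$, so their values of $a$ differ by at least $4\kappa$. Unless the record has already been contradicted, their words exist and satisfy
$$
a\le\min(\rho_1,k)\le a+\kappa+L,
$$
by (3.3) and $e(x^w)\le\kappa$. These values are distinct, and Lemma 3 applies at every splitting. The record therefore has probability at most $2^{-\sum o_w/36}$, the sum being over the listed pairs.

A union bound over the records shows that this sum is $O(m)$ outside an event of probability $e^{-6m}$. With (A.6), this proves (A.5). □

PROOF OF THEOREM 3. Let $G$ be the sum, over all switches, of $-\operatorname{sgn}E_w(x)$ times the indicator of $B_p$. If $I$ is the cyclic interval $\{p+1,\dots,p+\sigma\}$, then
$$
1[p<y]-1[(p+\sigma)\bmod M<y]=1[y\in I]-1[0\in I].
$$
Let $y^J$ be obtained from $y$ by setting the coordinates in $J$ to zero. Since $\Delta_{X_0}(y^J)=0$ for $J\ne\varnothing$,
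$$
\Delta_X(y)=\sum_{J\subseteq\{1,2,3\}}(-1)^{|J|}(\Delta_{X_0}+G)(y^J).
$$
It suffices to bound $\Delta_{X_0}+G$ everywhere.

Fix $y$ and one of the eight patterns of zero and nonzero coordinates of $t$. This selects one translate $Q=P+t$ of each of the $K$ independent nets. Apply Section 3 with test point $y-t$ for $P$. By Lemmas 1 and 2, with overwhelming probability,
$$
\sum_Q\Delta_Q(y)=\sum_PR_P(y-t)+O(m\kappa).\tag{A.7}
$$

Put $A_{P,w}=E_w(x)$ if $P$ has a full point $x$ for $w$, and $A_{P,w}=0$ otherwise. Consider a resonant triple $(x,i,j)$ with $r=m-i-j$. Necessarily $e(x)\ge2L$. If
$$
\kappa<i\le d_1-2\kappa,\qquad \kappa<j\le d_2-2\kappa,\qquad3\kappa\le r\le d_3-3\kappa,
$$
then $(i,j)$ lies in a window for which $x$ is full. Otherwise one of $i,j,r$ belongs to a set of $O(\kappa)$ values determined by $x$. Fixing any one of $i,j,r$ leaves at most $e(x)+1$ resonant triples for $x$. Lemma 4 therefore gives, with overwhelming probability,
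$$
\sum_PR_P(y-t)=\sum_P\sum_wA_{P,w}+O(m\kappa).\tag{A.8}
$$

Let $G_{Q,w}$ be the part of $G$ due to the dominant points of $Q$ for $w$. We claim that
$$
|A_{P,w}+G_{Q,w}(y)|\le2Z_{P,w}+1.\tag{A.9}
$$
By (4.1), only a dominant point within distance $1$ of $y$ contributes to $G_{Q,w}(y)$, and there is at most one such point.

If there is a full point and it is dominant, all its boxes contain $y$, by (4.1). The left side of (A.9) is then at most $1$.

Otherwise any contributing point is not full, so $|G_{Q,w}(y)|\le Z_{P,w}$. If a full point exists in this case, it is not dominant, and another point within distance $2$ of it has at least as large a value of $|E_w|$. That point is within distance $3$ of $y$ and is not full. Hence $|A_{P,w}|\le Z_{P,w}$, which proves (A.9).

Combine (A.7)–(A.9) with Lemma 5 and sum over the eight patterns. We obtain $(\Delta_{X_0}+G)(y)=O(m\kappa)$ outside an event of probability $O(e^{-5m})$. There are only $27^m<e^{4m}$ test points. □

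PROOF OF THEOREM 1. Take an output $X$ satisfying Theorem 3 and divide its coordinates by $M$. Each level of each factor occurs $8K$ times, so the error bound $O(m\kappa)$ extends to all real boxes $\prod_\nu[0,y_\nu)\subseteq[0,1]^3$.

List the points in increasing order of their third coordinate, and then delete that coordinate. The first $l$ points differ in at most $8K$ members from those with $x_3<l/|X|$. Thus every initial segment of this planar list has error $O(m\kappa)$ on all rectangles $[0,y_1)\times[0,y_2)$.

For large $n$, take $m=\lceil\log_3n\rceil$. Keep the first $n$ points, and give the $l$th the new third coordinate $(2l-1)/(2n)$. The resulting set has $nD^*=O(m\kappa)$. In each of the first two coordinates, replace the value of rank $l$ by $(2l-1)/(2n)$, breaking ties arbitrarily. The marginal error bounds show that every value moves by $O(m\kappa/n)$, so $D^*$ changes by $O(m\kappa/n)$. We obtain a member of $\mathscr U(n,n^3)$ satisfying (2.1). Bounded $n$ are covered by enlarging $C$. □

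PROOF OF THEOREM 2. Run Algorithm 1 independently for every $m\ge m_0$, and concatenate the planar lists from the preceding proof. Initial segments of a single list have already been bounded. It remains to bound the error of the union of the complete lists with indices $m_0\le m'\le m$. Switches do not affect this union.

For one net of size $M'=3^{m'}$ and a planar lattice test point, the error is
$$
\sum_p\big(1[p_1<y_1]-y_1/M'\big)\,1[p_2<y_2].
$$
Expand the first factor by the analogue of (3.2) for the first coordinate. The $r$th term is $\sum_t\omega_r(t)N_t$, where $N_t$ counts the points with $p_2<y_2$ in the $t$th subcell of the depth-$r$ cell of $y_1$. By the net property, the three numbers $N_t$ differ by at most one.

Condition on the splittings and the second-coordinate permutations, and reveal the first-coordinate permutations along $y_1$. At each step the three numbers are put in uniformly random order. The terms are therefore bounded martingale differences. A translation changes the planar error, taken at the translated test point, by $O(1)$, as in Lemma 1.

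For each of the eight translation patterns, the lists with $m'\le m$ give at most $m^{5/2}$ martingale differences. By Azuma's inequality, the total is $O(m^{7/4})$ at all test points of a grid of mesh $3^{-m}$, outside an event of probability $O(e^{-m})$. The translations and the rounding of a real test point to the individual grids add $O(m^{3/2})$.

These failure probabilities and those of Theorem 3 are summable in $m$. For large $m_0$, all the bounds hold simultaneously with positive probability. If the $n$th term lies in the list with index $m>m_0$, then $n\ge3^{m-1}$, and (2.1) follows. The finitely many remaining $n$ are covered by enlarging $C$. □
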